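\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hypertexnames=false]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ld}{{}^L}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
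\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\DR}{\mathrm{DR}}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Nt}{Nt}
\DeclareMathOperator{\Fl}{Fl}

\title{Fargues--Scholze parameters of singular depth $0$ representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
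We determine, on the whole Weil group, the Fargues--Scholze L-parameter of every irreducible depth $0$ representation of a connected reductive group over a non-archimedean local field. There is no hypothesis on the ramification of the group or on the residue characteristic. This extends a theorem of Cotner for non-singular supercuspidal representations. The answer is the DeBacker--Reeder parameter of a non-singular representation of a smaller group, which is found using parabolic induction and the cohomology of affine Deligne--Lusztig varieties. The main step is a non-vanishing theorem for this cohomology, which we deduce from a study of twisted traces on monodromic affine Hecke algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main theorem}

Let $F$ be a non-archimedean local field with residue field $\F_q$ of characteristic $p$, and let $G$ be a connected reductive $F$-group. Fargues and Scholze \cite{FS} attach a semisimple L-parameter $\rho^{\FS}(\pi)\colon W_F\to\ld G(\ol\Q_\ell)$ to each irreducible smooth $\ol\Q_\ell$-representation $\pi$ of $G(F)$. Cotner \cite[Theorem~1.1.1]{Cot26} proved that if $\pi$ is a \emph{non-singular supercuspidal} representation of depth $0$, then $\rho^{\FS}(\pi)$ is the parameter $\rho^{\DR}(\pi)$ of DeBacker--Reeder \cite{DR09} and Kaletha \cite{Kal21}. For singular $\pi$, he leaves open both the restriction of $\rho^{\FS}(\pi)$ to inertia and the harder problem of finding the full parameter \cite[Remark~5.3.6]{Cot26}.

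The formula of DeBacker--Reeder cannot be used as it stands for singular $\pi$. It always gives a parameter with finite image modulo the center, and this is already wrong for the trivial representation of a quaternion algebra. In \S\ref{ss:descent} we extend $\rho^{\DR}$ by a procedure called \emph{descent}, which uses only representation theory and the \'etale cohomology of perfect schemes over $\ol\F_q$. Our main result removes the words ``non-singular supercuspidal'' from Cotner's theorem.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro-main}
Let $G$ be any connected reductive $F$-group, and let $\pi$ be any irreducible $\ol\Q_\ell$-representation of $G(F)$ of depth $0$. Then $\pi$ admits a descent to a non-singular supercuspidal representation. The resulting L-parameter $\rho^{\DR}(\pi)\colon W_F\to\ld G(\ol\Q_\ell)$ is independent of the descent, and
\[
\rho^{\FS}(\pi)\sim\rho^{\DR}(\pi).
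\]
\end{thm}

\begin{cor}[Corollaries~\ref{cor:inertia} and~\ref{cor:irreducible}]\label{cor:intro}
Let $G$ and $\pi$ be as in Theorem~\ref{thm:intro-main}.
\begin{enumerate}
\item The restriction of $\rho^{\FS}(\pi)$ to inertia is the one attached to $\pi$ by Deligne--Lusztig theory.
\item $\rho^{\FS}(\pi)$ factors through no proper Levi subgroup of $\ld G$ if and only if $\pi$ is non-singular supercuspidal.
\end{enumerate}
\end{cor}

Earlier results for singular representations of general groups concern the restriction to inertia. Dat--Lanard \cite{DL22} proved tameness. Corollary~\ref{cor:intro}(1) is due to Eteve \cite{Ete23} for split groups over function fields, and it is obtained for unramified groups by Fu \cite{Fu26} (conditionally, in the version discussed in \cite{Cot26}). Cotner--Feng \cite[Theorem~1.1.1]{CF26} prove the analogues of both parts of the corollary for cuspidal representations of any depth, when $G$ is tamely ramified and $p$ does not divide the order of the Weyl group. For general linear groups and many classical groups, the full parameter is known through comparison with other correspondences; see \cite[\S1.2]{CF26}. Theorem~\ref{thm:intro-main} determines the image of Frobenius for all $G$, $F$ and $p$.

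\subsection{Extending the DeBacker--Reeder parametrization}\label{ss:descent}

\subsubsection{Non-singular representations}
A supercuspidal representation $\pi$ of depth $0$ is compactly induced from the stabilizer of a vertex of the reduced building \cite[Proposition~6.8]{MP96}. Deligne--Lusztig theory attaches to it a maximally unramified elliptic maximal torus $T\subset G$ and a depth $0$ character $\theta$ of $T(F)$. Let $E/F$ be a sufficiently large finite unramified extension. One calls $\pi$ \emph{non-singular} if $\theta\circ\mathrm{Nm}_{E/F}\circ\alpha^\vee$ is nontrivial on $\cO_E^\times$ for every relative root $\alpha$ of $G_E$, and \emph{singular} otherwise. In the non-singular case $\rho^{\DR}(\pi)=\ld j_{T,G}\circ\ld\theta$, where $\ld j_{T,G}$ is the L-embedding given by unramified $\chi$-data. See \cite[\S5.1]{Cot26}.

\subsubsection{Newton strata}
Let $LG$ be the perfect loop group of $G$ over $\ol\F_q$, with Frobenius $\phi$, and let $\Isoc_G=LG/\Ad_\phi LG$. We use the category $\Shv(\Isoc_G)$ of Zhu \cite[Theorems~1.1--1.3]{Zhu25}. For $b$ in the Kottwitz set $B(G)$, sheaves on the Newton stratum $i_b\colon\Isoc_{G,b}\to\Isoc_G$ are complexes of smooth representations of $G_b(F)$. If $b$ is not basic, then $G_b$ is an inner form of a proper Levi subgroup of the quasi-split form of $G$. The functor $i_1^!i_{b!}$ preserves compact objects, and we write $r_b$ for its right adjoint. Thus $r_b(\pi)$ is a complex of admissible representations of $G_b(F)$, with
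\begin{equation}\label{eqn:rb}
r_b(\pi)^K=\RHom_{G(F)}\bigl(i_1^!i_{b!}\cInd_K^{G_b(F)}\ol\Q_\ell,\ \pi\bigr)
\end{equation}
for open pro-$p$ subgroups $K\subset G_b(F)$. It is an analogue of a Jacquet module, but it can be nonzero for supercuspidal $\pi$. In \S\ref{sec:adl} we relate it to the cohomology of affine Deligne--Lusztig varieties.

\subsubsection{Descent}
Let $\pi$ be an irreducible depth $0$ representation of $G(F)$. Each of the following steps produces a group $G'$, an irreducible depth $0$ representation $\pi'$ of $G'(F)$, and an L-homomorphism $\ld j\colon\ld G'\to\ld G$.
\begin{enumerate}[label=(\Alph*)]
\item If $\pi$ is not supercuspidal, let $(G',\pi')$ be its supercuspidal support for normalized induction, and let $\ld j$ be the standard embedding.
\item If $\pi$ is supercuspidal and $Z(G)$ is not a torus, embed $Z(G_{\mathrm{sc}})$ in an $F$-torus $Z'$ and put $G'=(G\times Z')/Z(G_{\mathrm{sc}})$. Let $\pi'$ be any irreducible depth $0$ representation whose restriction to $G(F)$ contains $\pi$, and let $\ld j$ be dual to $G\subset G'$.
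\item If $\pi$ is supercuspidal and $Z(G)$ is a torus, let $G'=G_b$ for a non-basic $b$, and let $\pi'$ be any irreducible depth $0$ subquotient of the cohomology of $r_b(\pi)$. Let $\ld j=\ld j_b$ be the twisted embedding of \cite[\S IX.7.1]{FS}; it differs from the standard Levi embedding by the unramified twist dual to a square root of the modulus character.
\end{enumerate}

\begin{defn}\label{def:descent}
A \emph{descent} of $\pi$ is a finite, possibly empty, sequence of such steps which starts at $(G,\pi)$ and ends at a pair $(G_n,\pi_n)$ with $\pi_n$ non-singular supercuspidal. If $(T,\theta)$ is attached to $\pi_n$, we put
\[
\rho^{\DR}(\pi)=\ld j_1\circ\dots\circ\ld j_n\circ\ld j_{T,G_n}\circ\ld\theta .
\]
\end{defn}

\subsection{A non-vanishing theorem}

The parameter $\rho^{\FS}$ is compatible with steps (A) and (B) by \cite{FS}. We deduce its compatibility with (C) from the equivalence of Gleason--Hamann--Ivanov--Louren\c co--Zou \cite{GHILZ26} between torsion sheaves on $\Isoc_G$ and on $\Bun_G$. Cotner's theorem then applies to $\pi_n$. The real difficulty is to show that step (C) is available whenever it is needed.

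\begin{thm}[Theorem~\ref{thm:nonvanishing}]\label{thm:intro-nonvanishing}
Suppose $Z(G)$ is a torus. If $\pi$ is a singular supercuspidal representation of depth $0$, then for some non-basic $b$ the cohomology of $r_b(\pi)$ has an irreducible subquotient of depth $0$.
\end{thm}

This is an instance of the expectation that cuspidal sheaves have supercuspidal L-parameters; compare \cite{HHS24}, \cite{BMK26}. For unramified $G$ it should also be accessible through Zhu's tame categorical correspondence. Our proof does not use the dual group.

The idea is to record Frobenius weights. As in the work of Digne--Michel \cite{DM85} on finite groups, the weights in the $\pi$-part of the cohomology of affine Deligne--Lusztig varieties define a twisted trace $f$ on a Hecke algebra over $\CC[v^{\pm1}]$. If the theorem fails, then $f$ vanishes on every proper parabolic subalgebra. In the singular case we show that such a trace is supported at nontrivial torsion points of the Bernstein torus. Certain averages of $f$ therefore vanish at $v=1$. But one of these averages is, up to sign, a sum of positive multiples of the dimensions of the cuspidal types in $\pi$.

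\subsection{Outline of the paper}

Section~\ref{sec:hecke} is purely algebraic and concerns traces on Hecke algebras. In \S\ref{sec:adl} we construct the trace attached to $\pi$ and prove Theorem~\ref{thm:intro-nonvanishing}. In \S\ref{sec:llc} we prove Theorem~\ref{thm:intro-main} and its corollaries.

\subsection{Notation and conventions}

We fix a prime $\ell\neq p$ and a square root of $q$ in $\ol\Q_\ell$. Representations are smooth and, unless otherwise stated, have coefficients in $\ol\Q_\ell$. We write $I_F\subset W_F$ for the inertia subgroup, $\breve F$ for the completed maximal unramified extension of $F$, and $\sim$ for $\wh G$-conjugacy. For a point $x$ of the building, $G(F)_{x,0}$ is the parahoric subgroup and $G(F)_{x,0+}$ is its pro-unipotent radical. Their quotient is $\sG_x(\F_q)$ for a connected reductive group $\sG_x$.

\section{Traces on monodromic affine Hecke algebras}\label{sec:hecke}

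\subsection{The algebra}\label{ss:algebra}

Let $\Sigma$ be a reduced root system spanning a Euclidean space $V$, with Weyl group $W$ and base $\Delta$. A \emph{wall} of $\alpha\in\Sigma$ is a hyperplane $\langle\alpha,\cdot\rangle=n$ with $n\in\Z$. Let $W_{\af}$ be the group generated by the reflections in the walls, and let $\fc$ be the alcove in the dominant cone with vertex $0$. Let $Y$ be a lattice between the coroot and coweight lattices, let $t^\lambda$ denote translation by $\lambda\in Y$, and write
\[
\wt W=Y\rtimes W=W_{\af}\rtimes\Omega,
\]
where $\Omega$ is the stabilizer of $\fc$. Let $\langle\sigma\rangle$ be an infinite cyclic group acting on $V$ by linear isometries which preserve $\Delta$ and $Y$. The length $l(g)$ of $g\in\wt W\rtimes\langle\sigma\rangle$ is the number of walls separating $\fc$ from $g\fc$.

Let $W\rtimes\langle\sigma\rangle$ act on a finite abelian group, and let $\fo$ be a stable set of characters of that group. We let $Y$ act trivially on $\fo$. Suppose that for each wall $H$ we are given a function $e_H\colon\fo\to\{0,1\}$, equivariantly for $\wt W$ and $\sigma$, such that the reflection in $H$ fixes $\cL$ whenever $e_H(\cL)=1$. Put
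\[
\Sigma_\cL=\{\alpha\in\Sigma: e_H(\cL)=1\text{ for some wall $H$ of }\alpha\}.
\]
This is a root subsystem. We call $\cL$ \emph{singular} if $\Sigma_\cL\neq\emptyset$.

Let $R=\CC[v^{\pm1}]$, and let $1_\cL$ be the indicator function of $\cL\in\fo$. The \emph{monodromic affine Hecke algebra} $\bH$ is the $R$-algebra with basis $1_\cL T_w$ ($\cL\in\fo$, $w\in\wt W$) and relations
\[
T_w1_\cL=1_{w\cL}T_w,\qquad T_wT_{w'}=T_{ww'}\ \text{ if lengths add},\qquad T_s^2=1+(v-v^{-1})e_sT_s .
\]
Here $s$ is the reflection in a wall $H$ of $\fc$, and $e_s=e_H$. It is a direct factor of one of the generic algebras of \cite{Vig16}. In $\bH\rtimes\langle\sigma\rangle$ we put $T_{w\sigma^n}=T_w\sigma^n$ and $\ol T_g=(T_{g^{-1}})^{-1}$.

We recall the Bernstein presentation (\cite[\S3]{Lus89}, \cite[\S5]{Vig16}). There is a commutative subalgebra $\cA\cong R[Y]\otimes\CC^{\fo}$ with basis $1_\cL\Theta_\lambda$, where $\Theta_\lambda=T_{t^\lambda}$ for dominant $\lambda$, and $\bH=\bigoplus_{w\in W}T_w\cA$. For the reflection $s$ in $\alpha\in\Delta$ and for $a\in\cA$ we have
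\begin{equation}\label{eqn:bernstein}
T_sa-s(a)T_s=d_s\,(a-s(a))\in\cA,\qquad d_s=(v-v^{-1})\frac{e_s+e_s'\Theta_{-\alpha^\vee}}{1-\Theta_{-2\alpha^\vee}},
\end{equation}
where $e'_s$ belongs to the wall $\langle\alpha,\cdot\rangle=1$. The polynomial representation embeds $\bH$ in $\mathrm{Frac}(\cA)\rtimes W$ by
\begin{equation}\label{eqn:polynomial}
T_s=v^{e_s}s+d_s(1-s).
\end{equation}

Throughout, $I$ and $J$ denote $\sigma$-stable subsets of $\Delta$. A \emph{$J$-wall} is a wall of a root in the span of $J$. Let $\fc_J\supset\fc$ be the alcove for the $J$-walls, let $W_{J,\af}$ be their reflection group, and let $\wt W_J=Y\rtimes W_J$. The subalgebra $\bH_J=\bigoplus_{w\in W_J}T_w\cA$ is the monodromic Hecke algebra of $(\wt W_J,\fc_J)$, and its standard basis is given by
\begin{equation}\label{eqn:parabolic}
T^J_g=T_{t^\lambda}^{-1}T_{t^\lambda g}.
\end{equation}
Here $\lambda\in Y$ is fixed by $W_J$ and $\sigma$, and $\langle\alpha,\lambda\rangle$ is sufficiently large for $\alpha\in\Delta\setminus J$; see \cite{Vig15}. We put $\ol T^J_g=(T^J_{g^{-1}})^{-1}$.

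A \emph{trace} is an $R$-linear form $f$ on $\bH\sigma$ with $f(hm)=f(mh)$ for all $h\in\bH$ and $m\in\bH\sigma$.

\subsection{Normal elements}

The two lemmas of this subsection adapt ideas of He--Nie \cite{HN14}, \cite{HN15}. We include proofs because we need a bound on displacements.

\begin{defn}
An element $g\in\wt W_I\sigma$ is \emph{$I$-normal with vector $\nu\in V$} if the linear part of $g$ fixes $\nu$, and there is $y\in\ol\fc_I$ such that $gy=y+\nu$ and every $I$-wall through $y$ contains $y+\nu$. If $I=\Delta$ we say \emph{normal}.
\end{defn}

The possible vectors $\nu$ form a discrete set, since a fixed power of every $g$ is a translation in $Y$.

\begin{lemma}\label{lemma:reduction}
Let $g\in\wt W_I\sigma$ and $y\in\ol\fc_I$. Modulo commutators, $1_\cL T^I_g$ and $1_\cL\ol T^I_g$ are linear combinations of elements $1_{\cL'}T^I_{g'}$, where $g'\in W_{I,\af}\,g$ is $I$-normal with a vector of norm at most $|gy-y|$.
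\end{lemma}

\begin{proof}
We drop $I$ from the notation. The expansion of $\ol T_g$ involves only $T_{g'}$ with $g'\leq g$ in the Bruhat order. Such $g'$ satisfy $|g'y-y|\leq|gy-y|$, because reflecting $gy$ in a wall which separates $\fc$ from $g\fc$ does not increase its distance to $y$. So it suffices to treat $T_g$.

Let $\delta(g)$ be the minimum of $x\mapsto|gx-x|^2$ on $\ol\fc$. We may assume that it is attained at $y$. The coset $W_{\af}g$ has finitely many elements of each length, so we may induct lexicographically on $(l(g),\delta(g))$. The gradient of this function at $y$ is $-2\xi_0$, where
\[
\xi_0=(gy-y)+(g^{-1}y-y).
\]
If $\xi_0\neq0$, put $\xi=\xi_0$. If $\xi_0=0$, then the linear part of $g$ fixes $gy-y$, and we put $\xi=gy-y$.

Suppose that some wall of $\fc$ through $y$ strictly separates $y+\xi$ from $\fc$, and let $s$ be its reflection. This wall strictly separates $gy$ or $g^{-1}y$ from $\fc$. Hence $T_g=T_sT_{sg}$ or $T_g=T_{gs}T_s$, and $l(sgs)\leq l(g)$. Move the factor $T_s$ to the other end. This replaces $1_\cL T_g$ by $1_{s\cL}T_{sgs}$, plus possibly a term indexed by the shorter element $sg$ or $gs$. All these elements move $y$ the same distance as $g$ does. If $sgs$ has smaller length or smaller $\delta$ than $g$, we conclude by induction. Otherwise we replace $g$ by $sgs$. This replaces $\xi$ by $s\xi$, and so lowers the number of walls through $y$ separating $y+\xi$ from $\fc$.

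We may therefore assume that $y+\epsilon\xi\in\ol\fc$ for small $\epsilon>0$. The minimality of $y$ then forces $\xi_0=0$, and the point $y+\epsilon\xi$ shows that $g$ is normal with vector $gy-y$.
\end{proof}

Let $V_J\subset V$ be the subspace fixed by $W_J$ and $\sigma$. It is nonzero if $J\neq\Delta$, and no root outside the span of $J$ vanishes on it. For $\nu\in V_J$, let $E(J,\nu)\subset\bH_J\sigma$ be the span of the $1_\cL T^J_g$ for which $g$ is $J$-normal with vector $\nu$. The set of such $g$ is a union of cosets $W'g_0$, where $W'$ is the stabilizer in $W_{J,\af}$ of a point of $\ol\fc_J$ and $g_0\fc_J=\fc_J$. Thus $E(J,\nu)$ is also the span of the corresponding $1_\cL\ol T^J_g$.

\begin{lemma}\label{lemma:conjugation}
Let $J\subset I$, and let $g$ be $J$-normal with vector $\nu\in V_J$. There are an $I$-normal $W_{I,\af}$-conjugate $g'$ of $g$ and a unit $U\in\bH_I$, normalizing the set of idempotents $1_\cL$, with the following properties.
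\begin{enumerate}
\item If $\nu$ is $I$-dominant, then $T^J_g=UT^I_{g'}U^{-1}$.
\item If $-\nu$ is $I$-dominant, then $\ol T^J_g=U\ol T^I_{g'}U^{-1}$.
\item If $\nu=0$ and $J\neq\Delta$, then $g'$ fixes more than one point of $\ol\fc_I$.
\end{enumerate}
Moreover, every $I$-normal element occurs as $g'$ in (1) for some $J$, $\nu$ and $g$.
\end{lemma}

\begin{proof}
We take $I=\Delta$ to ease notation; the general case is the same argument inside $\bH_I$. Choose $y\in\ol\fc_J$ with $gy=y+\nu$. After moving $y$ along $V_J$, we may assume that all walls through $y$ are $J$-walls. Choose $z\in W_{\af}$ with $z\fc\subset\fc_J$ and $y\in z\ol\fc$. Then $g'=z^{-1}gz$ is normal. A neighborhood of $y$ in $y+V_J$ lies in $z\ol\fc$, which gives (3).

Let $\lambda$ be as in \eqref{eqn:parabolic}, and put $U=T_{t^\lambda}^{-1}T_{t^\lambda z}$. A reduced expression $z=s_1\cdots s_n$ gives a gallery from $\fc$ to $z\fc$ which crosses no $J$-wall. For large $\lambda$, the alcove $\fc$ is on the negative side of the image under $t^\lambda$ of each wall of this gallery. Hence $U=\prod_iT_{s_i}^{\pm1}$, where the sign records whether the $i$th wall is crossed in the positive direction. The linear part of $g$ permutes the positive roots outside the span of $J$. So the same signs occur with $t^\lambda g$ in place of $t^\lambda$, and
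\[
T_{t^\lambda gz}=T_{t^\lambda g}U.
\]

Suppose that $\nu$ is dominant. We claim that no wall between $t^\lambda z\fc$ and $t^\lambda gz\fc$ separates $\fc$ from $t^\lambda z\fc$. For $J$-walls this holds because $t^\lambda z\fc\subset\fc_J$. Any other such wall separates $y+\lambda$ from $y+\lambda+\nu$, so it has both $t^\lambda z\fc$ and $\fc$ on its negative side. This proves the claim, and hence $T_{t^\lambda gz}=T_{t^\lambda z}T_{g'}$. Comparing the two formulas gives $T^J_gU=UT_{g'}$, which is (1). For (2), apply this argument to $g^{-1}$ and invert.

Finally, let $g'$ be normal. Choose $z\in W_{\af}$ such that the vector $\nu$ of $g=zg'z^{-1}$ is dominant, and let $J$ be the set of simple roots orthogonal to $\nu$. An element of $W\sigma$ fixes $\nu$, so $\sigma\nu=\nu$, the set $J$ is $\sigma$-stable, and $g\in\wt W_J\sigma$. After multiplying $z$ by an element of $W_{J,\af}$ we have $z\fc\subset\fc_J$. This is the situation above.
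\end{proof}

\subsection{Cuspidal traces}

\begin{defn}\label{def:cuspidal}
A trace $f$ is \emph{cuspidal} if the following hold for all $\cL\in\fo$.
\begin{enumerate}
\item $f(1_\cL T_g)=0$ if $g$ fixes more than one point of $\ol\fc$.
\item $f(1_\cL T_g)=0$ if $g$ is normal with nonzero vector.
\item $f(1_\cL\ol T_g)=0$ if $g$ is normal with nonzero vector.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:parabolic}
A cuspidal trace vanishes on $\bH_J\sigma$ for all $J\neq\Delta$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lemma:reduction} and~\ref{lemma:conjugation}, it suffices to show that $f(E(J,\nu))=0$ for all $J\neq\Delta$ and $\nu\in V_J$. Suppose not. Let $\eta$ be the sum of the positive roots. Among the counterexamples with $|\nu|$ minimal, choose one with $\langle\eta,\nu\rangle$ maximal.

By Lemma~\ref{lemma:conjugation}(1),(3) and Definition~\ref{def:cuspidal}(1),(2), the vector $\nu$ is not dominant. Choose $\alpha\in\Delta$ with $\langle\alpha,\nu\rangle<0$, and let $I$ be the union of $J$ and the $\sigma$-orbit of $\alpha$. Then $-\nu$ is $I$-dominant. By Lemma~\ref{lemma:conjugation}(2) and Definition~\ref{def:cuspidal}(3), we have $I\neq\Delta$.

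Now apply, inside $\bH_I$, first Lemma~\ref{lemma:conjugation}(2), then Lemma~\ref{lemma:reduction}, and then the last assertion of Lemma~\ref{lemma:conjugation}. Modulo commutators, $E(J,\nu)$ lies in a sum of spaces $E(J',\nu')$, where $J'\subset I$, the vector $\nu'$ is $I$-dominant, and $|\nu'|\leq|\nu|$. These operations preserve cosets of $W_{I,\af}$, so $\nu'-\nu$ lies in the span of $I$. If $\eta_I$ is the sum of the positive roots in that span, then
\[
\langle\eta,\nu'-\nu\rangle=\langle\eta_I,\nu'\rangle-\langle\eta_I,\nu\rangle>0 .
\]
So $f$ vanishes on each $E(J',\nu')$, a contradiction.
\end{proof}

Let $k$ be an algebraic closure of $\CC(v)$. We extend scalars to $k$ until Theorem~\ref{thm:averages}. The traces which vanish on $\bH_J\sigma$ for all $J\neq\Delta$ form a module over the central subalgebra $\cA^W$. This module is finite-dimensional, since by Lemmas~\ref{lemma:reduction} and~\ref{lemma:conjugation} such a trace is determined by its restriction to $E(\Delta,0)$. So a cuspidal trace $f$ factors through $\bH'\sigma$, where $\bH'=\bH/\mathfrak a\bH$ for a $\sigma$-stable ideal $\mathfrak a\subset\cA^W$ of finite codimension.

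A \emph{weight} is a character $\chi=(t,\cL)$ of $\cA$, where $t\in\Hom(Y,k^\times)$ and $\cL\in\fo$. The image of $\cA$ in $\bH'$ is artinian, so we have idempotents $1_\chi\in\bH'$ with sum $1$. We say that $\chi$ is a \emph{weight of $f$} if $f(1_\chi\bH'\sigma)\neq0$. The next argument is modelled on the Langlands classification for Hecke algebras \cite{Eve96}; compare the results of \cite{EM97} and \cite{BC15} that simple modules are determined by their weights.

\begin{lemma}\label{lemma:torsion}
If $(t,\cL)$ is a weight of a cuspidal trace $f$, then $t$ has finite order.
\end{lemma}

\begin{proof}
Fix a group homomorphism $c\colon k^\times\to\RR$. For $\chi=(t,\cL)$, define $\mu(\chi)\in V$ by $\langle\mu(\chi),\lambda\rangle=c(t(\lambda))$. Let $\mu^+(\chi)$ be the point of the dominant cone nearest to $\mu(\chi)$, and put
\[
r(\chi)=|\mu^+(\chi)|=\max\{\langle\mu(\chi),\xi\rangle:\xi\text{ dominant},\ |\xi|\leq1\}.
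\]
Note that $r(\sigma\chi)=r(\chi)$. It suffices to prove that $r(\chi)=0$ for all weights of $f$. Indeed, applying this to $\pm c$ gives $\mu(\chi)=0$, and an element of $k^\times$ killed by every $c$ is a root of unity.

Let $\chi$ be a weight of $f$ with $r=r(\chi)$ maximal, and suppose that $r>0$. Let $\bH''$ be the quotient of $\bH'$ by the ideal generated by the $1_\psi$ with $r(\psi)>r$. Then $f$ factors through $\bH''\sigma$, and it is nonzero on $1_\chi\bH''\sigma1_\chi=1_\chi\bH''1_{\sigma\chi}\sigma$. Put $\mu^+=\mu^+(\sigma\chi)$, and let $J\neq\Delta$ be the set of simple roots orthogonal to $\mu^+$. We do not yet know that $J$ is $\sigma$-stable, but the subalgebra $\bH_J$ still makes sense. Let $N=\bH_J1_{\sigma\chi}\subset\bH''$.

By \eqref{eqn:bernstein}, each weight $\psi$ of the left $\cA$-module $N$ lies in the $W_J$-orbit of $\sigma\chi$. So $\langle\mu(\psi),\mu^+\rangle=r^2$. Since $r(\psi)\leq r$, this forces $\mu^+(\psi)=\mu^+$, that is,
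\[
\mu(\psi)=\mu^+-\sum_{\alpha\in J}c_\alpha\alpha\qquad\text{with }c_\alpha\geq0.
\]
Let $w\neq1$ have minimal length in $wW_J$. Then $wJ$ consists of positive roots and $w\mu^+$ is not dominant. For a dominant unit vector $\xi$ we get $\langle w\mu(\psi),\xi\rangle\leq\langle w\mu^+,\xi\rangle<r$. Hence $r(w\psi)<r$.

The module $\bH''1_{\sigma\chi}/N$ is spanned by the images of the $T_wN$ for these $w$. Filtering by $l(w)$ and using \eqref{eqn:bernstein}, we see that its weights are among the $w\psi$. So $\chi$ is not one of them, and $1_\chi\bH''1_{\sigma\chi}=1_\chi N$. In particular $\chi$ is a weight of $N$, so $\mu^+=\mu^+(\chi)=\sigma^{-1}\mu^+$. Thus $J$ is $\sigma$-stable and $f(\bH_J\sigma)\neq0$. This contradicts Proposition~\ref{prop:parabolic}.
\end{proof}

The following lemma is the only place where singularity is used.

\begin{lemma}\label{lemma:trivial-weight}
If $\cL$ is singular, then $(1,\cL)$ is not a weight of a cuspidal trace $f$.
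\end{lemma}

\begin{proof}
Use hats for completions over $\cA^W$ along the set of weights $\{1\}\times\fo$. The part of $f$ supported at these weights defines a trace $\wh f$ on $\wh\bH\sigma$ which vanishes on $\wh\bH_J\sigma$ for $J\neq\Delta$. Taking logarithms of the $\Theta_\lambda$ identifies each $\wh\cA_\cL=1_\cL\wh\cA$ with the ring of formal power series on $V$.

Let $s$ be the reflection in $\alpha\in\Delta$, and let $\cL'\in\fo$. If $\alpha\notin\Sigma_{\cL'}$, then $1_{\cL'}T_s=1_{\cL'}s$ by \eqref{eqn:polynomial}. If $\alpha\in\Sigma_{\cL'}$, then $1_{\cL'}d_s$ is a unit divided by $\log\Theta_{\alpha^\vee}$. So $1_{\cL'}(T_s-v^{e_s})$ is a unit multiple of the Demazure operator $1_{\cL'}(\log\Theta_{\alpha^\vee})^{-1}(1-s)$. It follows that $W_J\subset\wh\bH_J$ for all $J$. It also follows that $\wh\bH$ is generated by $\wh\cA$, by $W$, and by the Demazure operators of the roots of $\Sigma_{\cL'}$ on each $\wh\cA_{\cL'}$. Therefore
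\[
1_\cL\wh\bH\sigma1_\cL=\bigoplus_\gamma\cN\gamma .
\]
Here $\cN$ is the nil-Hecke algebra generated by $\wh\cA_\cL$ and the Demazure operators of $\Sigma_\cL$, and $\gamma$ runs over the elements of $W\sigma$ which fix $\cL$ and preserve the positive roots of $\Sigma_\cL$. We must show that $\wh f(\cN\gamma)=0$.

Let $\eta_\cL\neq0$ be the sum of the positive roots of $\Sigma_\cL$. It is fixed by $\gamma$. Conjugating by an element of $W$ which makes $\eta_\cL$ dominant carries $\gamma$ into $W_J\sigma$ for a $\sigma$-stable $J\neq\Delta$. Hence
\begin{equation}\label{eqn:kills-A}
\wh f(\wh\cA_\cL\gamma)=0 .
\end{equation}

Let $W_\cL$ be the Weyl group of $\Sigma_\cL$, and let $Z$ be the ring of $W_\cL$-invariants in $\wh\cA_\cL$. It is classical that $\wh\cA_\cL$ is finite free over $Z$ and that $\cN=\End_Z(\wh\cA_\cL)$. Let $\ol Z$ be the quotient of $Z$ by the ideal generated by all $z-\gamma(z)$. The restriction of $\wh f$ to $\cN\gamma$ factors through $\ol Z\otimes_Z\cN\gamma$, which is the full endomorphism ring of the free $\ol Z$-module $\ol Z\otimes_Z\wh\cA_\cL$. Thus $\wh f(h\gamma)=u(\Tr(h\gamma))$ for a linear form $u$ on $\ol Z$.

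Modulo the maximal ideal, $\Tr(\gamma)$ is the trace of $\gamma$ on the coinvariant algebra of $W_\cL$. This algebra is the associated graded of the ring of functions on the free orbit $W_\cL\eta_\cL$. So the trace is the number of fixed points of $\gamma$ on that orbit, which is positive. Hence $\Tr(\gamma)$ is a unit of $\ol Z$, and \eqref{eqn:kills-A} gives $u=0$.
\end{proof}

We return to $R$-valued traces. For $g\in\wt W\sigma$, put $f_1(g)=f(T_g)|_{v=1}$. This function is invariant under conjugation by $\wt W$. Call $g$ \emph{elliptic} if it has a unique fixed point in $V$.

\begin{thm}\label{thm:averages}
Suppose that every $\cL\in\fo$ is singular, and let $f$ be a cuspidal trace. Then for every elliptic $\gamma\in W\sigma$,
\[
\sum_{\lambda\in Y/(1-\gamma)Y}f_1(t^\lambda\gamma)=0 .
\]
\end{thm}

\begin{proof}
By Lemmas~\ref{lemma:torsion} and~\ref{lemma:trivial-weight}, there is $n\geq1$ such that $t^n=1$ and $t\neq1$ for every weight $(t,\cL)$ of $f$. Let $a=\sum\Theta_\lambda$, summed over representatives for $Y/nY$. Then $a$ vanishes at every weight of $f$, so $f(a^m\bH\sigma)=0$ for some $m$. At $v=1$, this says that the function $\lambda\mapsto f_1(t^\lambda\gamma)$ on the finite group $Y/(1-\gamma)Y$ is killed by a nonempty sum of translation operators. The sum of its values is therefore zero.
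\end{proof}

\section{Affine Deligne--Lusztig theory}\label{sec:adl}

\subsection{Inertial classes}\label{ss:classes}

Choose a maximal $\breve F$-split torus of $G$ which is defined over $F$ and contains a maximal $F$-split torus. Its reduced apartment $V$ contains a $\phi$-stable alcove $\fc$. Let $\cI\subset LG$ be the corresponding Iwahori group, let $\cI^+$ be its pro-unipotent radical, and let $\sT=\cI/\cI^+$. Let $\wt W$ be the Iwahori--Weyl group of the \emph{adjoint} group of $G$ over $\breve F$. Since $G$ is an inner form of a quasi-split group, $\phi$ acts on $V$ as $\omega\sigma$, where $\omega\in\Omega$ and $\sigma$ preserves $\fc$ and fixes one of its special vertices. We take that vertex as origin, and we write $\phi=\omega\sigma\in\wt W\sigma$. Each $w\in W_{\af}$ has a lift $\dot w$ to the neutral component of $LG$.

The group $W\rtimes\langle\sigma\rangle$ acts on the Kummer local systems $\cL$ on $\sT$, with $\omega\sigma$ acting as $\phi_*$. A wall $H$ determines a reductive quotient of semisimple rank one, and hence a coroot $\pm\alpha_H^\vee\colon\mathbf G_m\to\sT$. Put $e_H(\cL)=1$ if the pullback of $\cL$ along $\alpha_H^\vee$ is trivial, and $e_H(\cL)=0$ otherwise. Any $\sigma$-stable $W$-orbit $\fo$ of Kummer local systems now gives data as in \S\ref{ss:algebra}.

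Let $x\in\ol\fc$ be fixed by $\phi$. Its stabilizer $W_x\subset W_{\af}$ is the Weyl group of $\sG_x$. For $w\in W_x$, the local systems fixed by $w\phi$ correspond to the characters of the finite torus $\sT^{w\phi}$. Each of them defines a local system on the Deligne--Lusztig variety $X_w$ of $\sG_x$. We write $R_w(\cL)$ for the virtual character of $\sG_x(\F_q)$ on the dual of $\mathrm{R}\Gamma_c(X_w,\cL)$.

We say that a representation $\pi$ \emph{has class $\fo$} if, for some $x$, $w$ and $\cL\in\fo$, a constituent of $\pi^{G(F)_{x,0+}}$ occurs in $R_w(\cL)$. Every irreducible representation of depth $0$ has a class \cite[Corollary~7.7]{DL76}, and classes are $\sigma$-stable. The $\alpha_H^\vee$ are exactly the relative coroots of $G_{\breve F}$. So a depth $0$ supercuspidal representation of class $\fo$ is singular if and only if the elements of $\fo$ are singular.

\subsection{The trace attached to a representation}

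For the rest of this section, assume that $Z(G)$ is a torus, and fix a depth $0$ supercuspidal representation $\pi$ of class $\fo$. We consider mixed complexes defined over a sufficiently large finite field. For a complex $M$ with finite-dimensional mixed cohomology, put
\[
\rP(M)=\sum_{i,j}(-1)^i\dim\bigl(\text{weight $j$ part of }\rH^i(M)\bigr)\,v^j .
\]

For $\cL,\cL'\in\fo$, let ${}_\cL D_{\cL'}$ be the category of mixed complexes with bounded support on the neutral component of $LG$ which are $(\cI,\cL)$-equivariant on the left and $(\cI,\cL')$-equivariant on the right. If $\cL=w\cL'$, then $\cI\dot w\cI$ carries such a local system of rank one and weight $0$; otherwise it carries none. Let $\Delta_{w,\cL}$ and $\nabla_{w,\cL}$ be the $!$- and $*$-extensions of this local system, without shift. The map
\[
\mathrm{cl}(\cF)=\sum_{w\in W_{\af}}v^{l(w)}\rP(\cF_{\dot w})\,1_\cL T_w
\]
carries convolution over $\cI$ to multiplication in $\bH$, and
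\[
\mathrm{cl}(\Delta_{w,\cL})=v^{l(w)}1_\cL T_w,\qquad\mathrm{cl}(\nabla_{w,\cL})=v^{l(w)}1_\cL\ol T_w .
\]
This is standard; see \cite[\S3]{LY20} for finite flag varieties. The proof applies to every $G$: both families of objects are multiplicative when lengths add, so it is enough to work in the rank one reductive quotient attached to a wall $H$ of $\fc$. There the relevant stalks are $\mathrm{R}\Gamma_c$ and $\mathrm{R}\Gamma$ of $(\alpha_H^\vee)^*\cL$ on $\mathbf G_m$. Their weight polynomials are $(v^2-1)e_H(\cL)$ and $(1-v^2)e_H(\cL)$.

An object $\cF$ of ${}_\cL D_{\phi\cL}$ is equivariant for $\phi$-conjugation by $\cI$. So its pullback along $g\mapsto g^{-1}\phi(g)$ descends to a complex $\cF_{\Fl}$ on $\Fl=LG/\cI$. It is supported on a finite union of affine Deligne--Lusztig varieties $\{g\cI:g^{-1}\phi(g)\in\cI\dot w\cI\}$. With $\mathbf D$ denoting Verdier duality, put
\[
C(\cF)=\mathrm{R}\Gamma_c(\Fl,\mathbf D\cF_{\Fl}),\qquad M(\cF)=\RHom_{G(F)}(C(\cF),\pi).
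\]
The map $\Nt\colon LG/\Ad_\phi\cI\to\Isoc_G$ is ind-proper with fiber $\Fl$. Regard $\mathbf D\cF$ as a sheaf on its source, by $!$-pullback from a quotient of finite type. Base change \cite[\S3.4]{Zhu25} gives
\begin{equation}\label{eqn:base-change}
C(\cF)\cong i_1^!\Nt_*\mathbf D\cF .
\end{equation}
In particular $C(\cF)$ is compact, so $M(\cF)$ has finite-dimensional cohomology. Frobenius commutes with $G(F)$, so this cohomology is mixed.

\begin{prop}\label{prop:trace}
Let $\bH_{\af}\subset\bH$ be the span of the $1_\cL T_w$ with $w\in W_{\af}$. There is a linear form $f^\pi$ on $\bH_{\af}T_\phi$ such that
\[
f^\pi(\mathrm{cl}(\cF)T_\phi)=\rP(M(\cF))\qquad\text{for all }\cL\in\fo\text{ and }\cF\in{}_\cL D_{\phi\cL},
\]
and such that $f^\pi(hm)=f^\pi(mh)$ for all $h\in\bH_{\af}$ and $m\in\bH_{\af}T_\phi$.
\end{prop}

\begin{proof}
Put $f^\pi(1_\cL T_{w\phi})=v^{-l(w)}\rP(M(\Delta_{w,\cL}))$ if $w\phi$ fixes $\cL$, and $f^\pi(1_\cL T_{w\phi})=0$ otherwise. The first property follows by filtering $\cF$ by the orbits. For the second, it suffices to show that
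\[
C(\cF\star\cG)\cong C(\cG\star\phi_*\cF)\qquad\text{for }\cF\in{}_\cL D_{\cL'},\ \cG\in{}_{\cL'}D_{\phi\cL}.
\]
By proper base change, the left side is $\mathrm{R}\Gamma_c$ of the dual of the complex on $\Fl\times\Fl$ with stalks $\cF_{g_0^{-1}g_1}\otimes\cG_{g_1^{-1}\phi(g_0)}$. The right side has a similar description. The two complexes correspond under $(g_0,g_1)\mapsto(g_1,\phi(g_0))$. This is an automorphism of the perfect ind-scheme $\Fl\times\Fl$, and it commutes with $G(F)$ and with Frobenius.
\end{proof}

\begin{lemma}\label{lemma:finite}
Let $w\in W_{\af}$, and suppose that $w\phi$ fixes $\cL\in\fo$ and a point $x\in\ol\fc$. Then $\phi x=x$ and $w\in W_x$, and
\[
f^\pi(1_\cL T_{w\phi})|_{v=1}=\bigl\langle R_w(\cL),\pi^{G(F)_{x,0+}}\bigr\rangle .
\]
If $w\phi$ fixes more than one point of $\ol\fc$, then $f^\pi(1_\cL T_{w\phi})=0$.
\end{lemma}

\begin{proof}
The first assertion holds because $\ol\fc$ is a fundamental domain for $W_{\af}$. By Lang's theorem, the affine Deligne--Lusztig variety of $w$ is $G(F)\times^{G(F)_{x,0}}X_w$. So $C(\Delta_{w,\cL})$ is compactly induced from the dual of $\mathrm{R}\Gamma_c(X_w,\cL)$, and the formula is Frobenius reciprocity. If $w\phi$ fixes two points of $\ol\fc$, take $x$ to be their midpoint. It is not a vertex of the building over $F$, so $\pi^{G(F)_{x,0+}}=0$ by supercuspidality \cite[\S6]{MP96}.
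\end{proof}

\begin{lemma}\label{lemma:nonbasic}
Let $w\in W_{\af}$, and suppose that $w\phi$ is normal with nonzero vector and fixes $\cL\in\fo$. Then the class $b\in B(G)$ of $\dot w$ is not basic, and $f^\pi(1_\cL T_{w\phi})=0$. If $f^\pi(1_\cL\ol T_{w\phi})\neq0$, then the cohomology of $r_b(\pi)$ has an irreducible depth $0$ subquotient with a class contained in $\fo$.
\end{lemma}

\begin{proof}
Let $y$ and $\nu\neq0$ be as in the definition of normality, and let $\cP\supset\cI$ be the parahoric group of $y$. Write $w=uw_0$, where $u\in W_y$ and $w_0$ has minimal length in $W_yw$. The walls through $y$ are the same as the walls through $y+\nu$, so $w_0\phi$ normalizes $W_y$ and its set of simple reflections. The length of $(w_0\phi)^n$ is the number of walls separating $y$ from $y+n\nu$, which is $n\,l(w_0)$. Thus $w_0$ is $\phi$-straight, with non-central Newton point.

We recall the geometry of such elements from \cite[Theorems~3.5 and~4.8]{He14} and \cite[Proposition~3.20]{Zhu25}. By straightness and Lang's theorem, $\cP\dot w_0\phi(\cP)$ is a single orbit for $\phi$-conjugation by $\cP$. So $\cI\dot w\cI$ lies in the non-basic class $b$ of $\dot w_0$. The group $P_b=G_b(F)\cap\cP$ is a parahoric subgroup of $G_b(F)$. Its reductive quotient is that of $\cP$, with Frobenius $\dot w_0\phi$. Finally,
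\[
\{g\cI:g^{-1}\dot w_0\phi(g)\in\cI\dot w\cI\}=G_b(F)\times^{P_b}X_u ,
\]
where $X_u\subset\cP/\cI$ is a Deligne--Lusztig variety for this reductive quotient.

Since $b\neq1$, we have $(\Delta_{w,\cL})_{\Fl}=0$, and so $f^\pi(1_\cL T_{w\phi})=0$. The complex $\mathbf D\nabla_{w,\cL}$ is extended by zero from $\cI\dot w\cI$, and $\Nt$ is ind-proper. Hence
\[
\Nt_*\mathbf D\nabla_{w,\cL}\cong i_{b!}N,\qquad N=\cInd_{P_b}^{G_b(F)}\mathrm{R}\Gamma_c(X_u,\cL^{-1})[n]
\]
for some $n\in\Z$. By \eqref{eqn:base-change} we get $M(\nabla_{w,\cL})\cong\RHom_{G_b(F)}(N,r_b(\pi))$. If this is nonzero, then the cohomology of $r_b(\pi)$ has an irreducible subquotient which contains a constituent of $\rH^*_c(X_u,\cL^{-1})$. By \cite[Theorem~6.2]{DL76}, that constituent lies in the same geometric series as the constituents of $R_u(\cL)$.
\end{proof}

\begin{example}
Let $G(F)=D^\times/F^\times$ for a quaternion division algebra $D$, and let $\pi$ be trivial. Then $\phi$ exchanges the two walls of $\fc$, and $s\phi$ is a translation for either simple reflection $s$. We have $f^\pi(T_\phi)=1$ and $f^\pi(T_{s\phi})=0$, so $f^\pi(\ol T_{s\phi})=v^{-1}-v$. Here $G_b=\mathbf G_m$, and $M(\nabla_s)$ is the cohomology of a punctured line. Its Euler characteristic is zero, which is why we keep track of weights.
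\end{example}

\subsection{Non-vanishing}

\begin{thm}\label{thm:nonvanishing}
Suppose that $Z(G)$ is a torus, and let $\pi$ be a singular depth $0$ supercuspidal representation of class $\fo$. Then for some non-basic $b\in B(G)$, the cohomology of $r_b(\pi)$ has an irreducible depth $0$ subquotient with a class contained in $\fo$.
\end{thm}

\begin{proof}
Suppose not. Extend $f^\pi$ by zero to $\bH\sigma$, and put $f(m)=\sum_{\omega'\in\Omega}f^\pi(T_{\omega'}mT_{\omega'}^{-1})$. This is a trace by Proposition~\ref{prop:trace}. It is cuspidal by Lemmas~\ref{lemma:finite} and~\ref{lemma:nonbasic}, since the conditions of Definition~\ref{def:cuspidal} are stable under $\Omega$. Consider
\[
S=\sum_{g}\frac{f_1(g)}{|Z_{\wt W}(g)|\cdot|\sT^g|},
\]
where $g$ runs over the $\wt W$-conjugacy classes of elliptic elements of $\wt W\sigma$. The finite group $\sT^g$ depends only on the linear part $\gamma$ of $g$. Grouping the terms by $\gamma$ and using Theorem~\ref{thm:averages}, we find
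\[
S=\frac1{|W|}\sum_{\gamma\in W\sigma\text{ elliptic}}\frac1{|\sT^\gamma|}\sum_{\lambda\in Y/(1-\gamma)Y}f_1(t^\lambda\gamma)=0 .
\]

We now group the terms by fixed points instead. The class function $f_1$ is induced from the corresponding function on $W_{\af}\phi$ defined by $f^\pi$. So $S$ equals the analogous sum for $f^\pi$ over elliptic $W_{\af}$-classes in $W_{\af}\phi$. The fixed point of such a class is conjugate to a unique $x\in\ol\fc$, and $x$ is a vertex of the building over $F$. By Lemma~\ref{lemma:finite},
\[
S=\sum_x\frac1{|W_x|}\sum_{\substack{w\in W_x\\ w\phi\text{ elliptic}}}\ \sum_{\substack{\cL\in\fo\\ w\phi\cL=\cL}}\frac{\langle R_w(\cL),\pi_x\rangle}{|\sT^{w\phi}|},
\]
where $x$ runs over these vertices, and $\pi_x$ is the part of $\pi^{G(F)_{x,0+}}$ lying in the geometric series given by $\fo$.

On the other hand, the decomposition of the regular character \cite[Theorem~7.1, Proposition~7.5]{DL76} gives
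\[
\frac{\dim\pi_x}{|\sG_x(\F_q)|_{p'}}=\frac1{|W_x|}\sum_{w\in W_x}(-1)^{l(w)}\sum_{\substack{\cL\in\fo\\ w\phi\cL=\cL}}\frac{\langle R_w(\cL),\pi_x\rangle}{|\sT^{w\phi}|}.
\]
Since $\pi_x$ is cuspidal, only elliptic $w\phi$ contribute. For these, the linear part of $w\phi$ has determinant $(-1)^{\dim V}$, so the sign $(-1)^{l(w)}$ is independent of $x$ and $w$. Therefore
\[
S=\pm\sum_x\frac{\dim\pi_x}{|\sG_x(\F_q)|_{p'}}.
\]
Some $\pi_x$ is nonzero because $\pi$ has class $\fo$. So $S\neq0$, a contradiction.
\end{proof}

\begin{remark}
The Newton point of $b$ can be bounded in terms of the absolute root system of $G$, independently of $F$ and $\pi$. Indeed, by Lemma~\ref{lemma:reduction}, the $\CC(v)$-valued traces satisfying conditions (1) and (2) of Definition~\ref{def:cuspidal} form a finite-dimensional space. So finitely many instances of condition (3) imply all of them. Moreover, for a given absolute root system there are only finitely many possibilities for $(\wt W,\sigma,\fo,(e_H))$ up to isomorphism, regarding $\fo$ as a set with a group action.
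\end{remark}

\section{Applications to the depth 0 Local Langlands Correspondence}\label{sec:llc}

\subsection{The Fargues--Scholze parametrization}

Suppose that $Z(G)$ is a torus. Then $G$ is the inner twist of its quasi-split form by a basic isocrystal, and twisting identifies the stacks $\Isoc$, and also the stacks $\Bun$, of the two groups. Let $\cO=\Z_\ell[\sqrt q]$ and $\Lambda=\cO/\ell^n$. Let $j_b$ be the inclusion of the stratum of $\Bun_G$ indexed by $b$, and let $j_{b\sharp}$ be the left adjoint of $j_b^*$. We use the following two results.
\begin{enumerate}
\item There is a $\Lambda$-linear equivalence $\Shv(\Isoc_G,\Lambda)\simeq D(\Bun_G,\Lambda)$ which carries $i_{b!}$ to $j_{b\sharp}$, and hence $i_b^!$ to $j_b^*$, for every $b$. This is the main theorem of \cite{GHILZ26}.
\item The excursion algebra of $G$ acts on the identity functor of $D(\Bun_G,\Lambda)$. On the image of $j_{b\sharp}$, an element $z$ acts as the excursion operator $\ld j_b^*z$ of $G_b$ \cite[\S IX.7.1, Theorem~IX.7.2]{FS}.
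\end{enumerate}
The first result is for torsion coefficients, so a passage to characteristic $0$ is needed.

\begin{prop}\label{prop:compatibility}
Suppose that $Z(G)$ is a torus, and let $\pi$ be an irreducible supercuspidal representation of $G(F)$. If $\pi'$ is an irreducible subquotient of the cohomology of $r_b(\pi)$, then
\[
\rho^{\FS}(\pi)\sim\ld j_b\circ\rho^{\FS}(\pi').
\]
\end{prop}

\begin{proof}
A character of $(G/G_{\mathrm{der}})(F)$ defines a rank one local system on $\Isoc_G$, so $r_b$ commutes with twisting by such characters. So does $\rho^{\FS}$, by \cite[Theorem~I.9.6(ii)]{FS}. We may therefore assume that $\pi$ has central character of finite order. Then $\pi$ has a stable $\ol\Z_\ell$-lattice.

Choose an open pro-$p$ subgroup $K\subset G_b(F)$ with $\pi'^K\neq0$, and let $C=i_1^!i_{b!}\cInd_K^{G_b(F)}\cO$. This complex is compact. Its cohomology groups are therefore finitely generated $\cO[G(F)]$-modules, by the noetherianity theorem of \cite{DHKM24}. Let $z$ be an excursion operator defined over $\cO$. It acts on $C$ in two ways: through the Bernstein center of $G(F)$, and through that of $G_b(F)$ as $\ld j_b^*z$. Let $d$ be the difference of the two actions. By (1) and (2), $d$ vanishes on $C\otimes^{\mathbf L}\cO/\ell^n$ for all $n$. So for every cohomology group $H$ of $C$,
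\begin{equation}\label{eqn:divisible}
dH\subset\bigcap_n\ell^nH .
\end{equation}

By \eqref{eqn:rb}, the space $\pi'^K$ is a subquotient of the cohomology of $\RHom_{G(F)}(C,\pi)$. On it, $d$ acts by the scalar
\[
c=z(\rho^{\FS}(\pi))-z(\ld j_b\circ\rho^{\FS}(\pi')).
\]
So for some $H$, the operator $d-c$ is not invertible on $\Ext^*_{G(F)}(H_{\ol\Q_\ell},\pi)$. Let $H'$ be the localization of $H_{\ol\Q_\ell}$ at the maximal ideal of the Bernstein center defined by $\pi$. Then $d-c$ is not invertible on the noetherian object $H'$, so it is not surjective. Since $\pi$ is supercuspidal, it is the only irreducible representation at this maximal ideal. Hence there is a nonzero equivariant map $u\colon H\to\pi$ with $u\circ d=cu$.

The image of $u$ is finitely generated, so it lies in a lattice. By \eqref{eqn:divisible} we get $u\circ d=0$, and so $c=0$. Excursion operators separate semisimple L-parameters, so the proposition follows.
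\end{proof}

\subsection{The comparison theorem}

For wildly ramified groups, a depth $0$ representation need not extend to a depth $0$ representation along an arbitrary embedding with the same derived group. The embedding in step (B) is chosen to avoid this problem.

\begin{lemma}\label{lemma:embedding}
Let $G'=(G\times Z')/Z(G_{\mathrm{sc}})$ be as in step (B). Then $Z(G')$ is a torus. Every depth $0$ supercuspidal representation $\pi$ of $G(F)$ is contained in the restriction of a depth $0$ supercuspidal representation of $G'(F)$.
\end{lemma}

\begin{proof}
The center of $G'$ is a quotient of the torus $Z(G)^\circ_{\mathrm{red}}\times Z'$. The homomorphism $(G_{\mathrm{sc}}\times Z')/Z(G_{\mathrm{sc}})\to G'$ splits the exact sequence of Galois modules
\[
0\to\pi_1(G)\to\pi_1(G')\to X_*(Z'/Z(G_{\mathrm{sc}}))\to0 .
\]
So $\pi_1(G)_{I_F}\to\pi_1(G')_{I_F}$ is injective. A parahoric subgroup is the intersection of a point stabilizer with the kernel of the Kottwitz homomorphism. Hence $G'(F)_{x,0}\cap G(F)=G(F)_{x,0}$. It follows that $G'(F)_{x,0+}\cap G(F)=G(F)_{x,0+}$, since the left side is a normal pro-$p$ subgroup of $G(F)_{x,0}$ containing the right side.

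Write $\pi=\cInd_{G(F)_x}^{G(F)}\tau$, where $x$ is a vertex of the reduced building and $\tau$ is an irreducible cuspidal representation of $G(F)_x/G(F)_{x,0+}$. This group is a normal subgroup of $G'(F)_x/G'(F)_{x,0+}$, which is finite modulo its center. So $\tau$ is contained in an irreducible representation $\tau'$ of the larger group, and $\tau'$ is cuspidal. The compact induction of $\tau'$ has the required properties.
\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive $F$-group. Every irreducible depth $0$ representation $\pi$ of $G(F)$ admits a descent. For every descent, the parameter of Definition~\ref{def:descent} satisfies $\rho^{\DR}(\pi)\sim\rho^{\FS}(\pi)$.
\end{thm}

\begin{proof}
If $\pi$ is not a non-singular supercuspidal representation, then one of the three steps can be carried out. For (A) this holds because parabolic induction preserves depth \cite[Theorem~5.2]{MP96}. For (B) it is Lemma~\ref{lemma:embedding}, and for (C) it is Theorem~\ref{thm:nonvanishing}. Steps (A) and (C) lower the absolute semisimple rank, and they preserve the property that the center is a torus. Step (B) preserves that rank and makes the center a torus. So the process stops, and a descent exists.

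For each step we have $\rho^{\FS}(\pi)\sim\ld j\circ\rho^{\FS}(\pi')$. This is \cite[Theorem~I.9.6(viii)]{FS} for (A), \cite[Theorem~I.9.6(v)]{FS} for (B), and Proposition~\ref{prop:compatibility} for (C). Finally, $\rho^{\FS}(\pi_n)\sim\ld j_{T,G_n}\circ\ld\theta$ by \cite[Theorem~1.1.1]{Cot26}.
\end{proof}

A class $\fo$ as in \S\ref{ss:classes} defines an inertial L-parameter $\rho_\fo$ as follows. Let $T_0$ be the centralizer of the maximal $\breve F$-split torus chosen there. For a sufficiently large unramified extension $E/F$, a local system $\cL\in\fo$ gives a depth $0$ character of the parahoric subgroup of $T_0(E)$. We normalize this correspondence so that $R_w(\cL)$ is the Deligne--Lusztig induction of the character corresponding to $\cL$. Extend the character to $T_0(E)$, restrict its L-parameter to $I_F$, and compose with $\wh T_0\rtimes I_F\subset\wh G\rtimes I_F$. Up to conjugacy the result $\rho_\fo$ depends only on $\fo$, since the correspondence for tori is compatible with norms.

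\begin{cor}\label{cor:inertia}
If $\pi$ is irreducible of class $\fo$, then $\rho^{\FS}(\pi)|_{I_F}\sim\rho_\fo$.
\end{cor}

\begin{proof}
If $\pi$ is non-singular supercuspidal, this follows from the definition of $\rho^{\DR}$, because the $\chi$-data are unramified. In general, we can choose each step of a descent so that $\pi'$ has a class $\fo'$ with $\ld j\circ\rho_{\fo'}\sim\rho_\fo$. For (A), this follows from \cite[Theorem~6.11]{MP96} and the compatibility of Deligne--Lusztig induction with Harish-Chandra induction. For (B), the local systems in $\fo'$ restrict to those in $\fo$. For (C), it is part of Theorem~\ref{thm:nonvanishing}, since the twist in $\ld j_b$ is unramified.
\end{proof}

\begin{cor}\label{cor:irreducible}
Let $\pi$ be irreducible of depth $0$. Then $\rho^{\FS}(\pi)$ factors through no proper Levi subgroup of $\ld G$ if and only if $\pi$ is non-singular supercuspidal. If $Z(G)$ is a torus and $\pi$ is supercuspidal, then this holds if and only if $r_b(\pi)=0$ for all non-basic $b$.
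\end{cor}

\begin{proof}
If $\pi$ is non-singular supercuspidal, then the centralizer of $\rho^{\DR}(\pi)$ is finite modulo $Z(\wh G)^{W_F}$ \cite[\S5.1]{Cot26}. So this parameter factors through no proper Levi subgroup, and Proposition~\ref{prop:compatibility} gives the vanishing of $r_b(\pi)$. Otherwise, every descent of $\pi$ contains a step (A) or (C), since step (B) preserves singularity. We conclude by Theorems~\ref{thm:main} and~\ref{thm:nonvanishing}.
\end{proof}

\begin{remark}
Since $\rho^{\FS}$ commutes with reduction modulo $\ell$, Theorem~\ref{thm:main} also determines the parameter of every irreducible constituent of the reduction of an integral irreducible representation of depth $0$.
\end{remark}

\begin{remark}
The description of $\rho^{\FS}(\pi)$ in Theorem~\ref{thm:main} is recursive. It takes at most $r+1$ steps, where $r$ is the absolute semisimple rank of $G$. We have not converted it into a closed formula in terms of Lusztig's labels for the cuspidal representations of finite reductive groups. Nor have we compared it with the depth $0$ correspondences which are constructed from those labels.
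\end{remark}

\end{document}
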